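\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newcommand{\br}{\mathbb R}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\ssm}{\smallsetminus}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Int}{int}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{MainThm}{Theorem}
\newtheorem{MainCor}[MainThm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem*{Problem}{Problem}
\numberwithin{equation}{section}

\title[Diffeomorphisms isotopic to the identity are commutators]{Diffeomorphisms isotopic to the identity are commutators in dimension at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}

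\begin{document}

\begin{abstract}
We prove that, on a closed manifold of dimension at least three, every diffeomorphism isotopic to the identity is the commutator of two such diffeomorphisms.
Thus the analogue of Ore's conjecture holds for these diffeomorphism groups, whatever the topology of the manifold.
As a corollary, flat bundles over a surface of positive genus can have arbitrary boundary holonomy in the identity component.
\end{abstract}

\maketitle

\section{Introduction}

Ore \cite{Ore} conjectured that every element of a finite nonabelian simple group is a commutator, and the proof was completed by Liebeck--O'Brien--Shalev--Tiep \cite{LOST}.
Manifolds supply a large family of infinite simple groups for which the same question can be asked.
For a closed connected manifold \(M\), Thurston \cite{Thurston} proved that \(\Diff_0(M)\), the group of \(C^\infty\) diffeomorphisms isotopic to the identity, is simple.
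Each of its elements is therefore a product of commutators, and the least number of factors that always suffices is its \emph{commutator width}.

Burago--Ivanov--Polterovich \cite{BIP} bounded this width by four for spheres and by ten for three-manifolds.
Tsuboi \cite{TsuboiUniform,TsuboiEven} showed that it is finite in all dimensions other than two and four.
The best general bounds we know in the literature are four in odd dimensions and, in even dimensions at least six, a bound depending on a triangulation of \(M\); see Fukui--Rybicki--Yagasaki \cite{FRY}.
In contrast, Bowden--Hensel--Webb \cite{BHW} proved that the width is infinite for orientable surfaces of positive genus.

Width one has been established for some manifolds with very simple topology.
Tsuboi \cite{TsuboiOne} obtained it for \(\Homeo_0(\mathbb S^n)\).
Bhat--Vlamis \cite{BV} obtained it for \(\Homeo_0(\br^n)\) and \(\Homeo_0(\mathbb S^n\times\br)\), raised the question for diffeomorphisms, and answered it for annuli in certain dimensions.
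We show that, for closed manifolds of dimension at least three, no hypothesis on the topology is needed.

\begin{MainThm}\label{thm:main}
Let \(M\) be a closed connected smooth manifold of dimension at least three.
For every \(f\in\Diff_0(M)\) there exist \(a,b\in\Diff_0(M)\) such that \(f=aba^{-1}b^{-1}\).
\end{MainThm}

As in \cite{TsuboiOne,BV}, we look for \(b\) with dynamics so strong that \(b\) and \(fb\) are conjugate.
On a sphere the attractor of \(b\) can be a point.
In general the attractor and the repeller must carry the topology of \(M\), and strong dynamics gives only a conjugacy \(a\) away from them.
What remains is an error supported in an arbitrarily thin neighborhood of a set of dimension less than \(\frac12\dim M\).
The error need not be small, since it can move points a long way along this set.

By altering \(a\) and \(b\), one can move the error along the orbits of the group \(\langle a,b\rangle\).
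The heart of the proof is the construction of a word in \(a\) and \(b\) that sends a neighborhood of the attractor back into itself by a map that we are free to adjust.
We make this return map equicontinuous.
The error can then be cut into small fragments and sent around the loop repeatedly, and the fragments stay small.
On each circuit one fragment leaves the loop for a ball in which commutators can be cancelled.

Several ingredients are borrowed.
Factoring a diffeomorphism along dual skeleta, and spreading its fragments over displaced copies of its support, come from \cite{BIP,TsuboiUniform}; the latter trick descends from Anderson \cite{Anderson}.
Conjugating \(f\) first to obtain a shorter factorization is modeled on the use of the Gauss decomposition by Ellers--Gordeev \cite{EG}.
The reordering of finger moves is familiar from four-dimensional topology \cite{Quinn}, and the dynamics of a diffeomorphism composed with a long gradient flow goes back to Smale and Shub--Sullivan \cite{SS}.

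\begin{MainCor}\label{cor:main}
Let \(M\) be as in Theorem~\ref{thm:main}.
\begin{enumerate}[(1)]
\item If \(F\) is a compact connected oriented surface of positive genus with \(r\geq1\) boundary components, then any \(f_1,\dots,f_r\in\Diff_0(M)\) are the boundary holonomies of a homomorphism \(\pi_1(F)\to\Diff_0(M)\).
\item Every element of \(\Diff_0(M)\) is a product of three squares.
\end{enumerate}
\end{MainCor}

\subsection*{A remark on homeomorphisms}
Our argument uses differentiability, both for transversality and to bound the Hausdorff dimension of invariant sets.
It does not cover homeomorphisms, and so we leave the following question open.

\begin{Problem}
Does \(\Homeo_0(M)\) have commutator width one for every closed manifold \(M\) of dimension at least three?
\end{Problem}

\section{Preliminaries}\label{sec:prelim}

Throughout, \(M\) is closed and connected of dimension \(n\geq3\), and \(k=\lfloor (n-1)/2\rfloor\).
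Thus \(1\leq k\leq n-2\) and \(2k<n\).
For a manifold \(U\), let \(G(U)\) be the group of diffeomorphisms joined to the identity by a compactly supported isotopy.
When \(U\subset M\) is open, we regard \(G(U)\) as a subgroup of \(G=\Diff_0(M)\).
We write \(g^h=h^{-1}gh\), and we fix a nontrivial \(f\in G\), which we are free to replace by a conjugate.
The dimension of a set means its Hausdorff dimension.
A set is \emph{slim} if it is a countable union of smoothly embedded closed discs of dimension at most \(k\).

We use the fragmentation lemma \cite{Banyaga}: a compactly supported isotopy is a product of isotopies, each supported in a member of a given open cover.
We also need the following two theorems.

\begin{Thm}[{\cite{BIP,TsuboiUniform}}]\label{thm:ball}
Every element of \(G(\br^n)\) is a product of two commutators in \(G(\br^n)\). \qed
\end{Thm}

\begin{Thm}[Douady--Oesterl\'e {\cite{DO,NR}}]\label{thm:DO}
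Let \(g\) be a diffeomorphism of a Riemannian manifold, and let \(X\) be a compact set with \(gX=X\).
If \(\|\bigwedge^d Dg\|<1\) on \(X\), then \(\dim X<d\). \qed
\end{Thm}

The usual statement allows real \(d\) and concludes that \(\dim X\leq d\).
The strict inequality follows because the hypothesis is open in \(d\).
Next is the form of general position that we use.

\begin{Lem}[General position]\label{lem:gp}
Let \(\theta\) range over a neighborhood of the identity in the group of diffeomorphisms supported in a fixed compact set, and let \(F_\theta\colon P\to N\) be smooth maps depending smoothly on \(\theta\).
Let \(Z\subset N\) be \(\sigma\)-compact, with \(\dim P+\dim Z<\dim N\).
Suppose that, whenever \(F_\theta(x)\in Z\), the derivative of \(F_\theta(x)\) with respect to \(\theta\) is onto.
Then \(F_\theta(P)\cap Z=\varnothing\) for a residual set of \(\theta\).
\end{Lem}

\begin{proof}
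By Baire's theorem it suffices to treat compact subsets of \(P\) and \(Z\), for which the conclusion is an open condition.
By compactness, any \(\theta\) lies in a family with finitely many parameters whose evaluation map is a submersion at the relevant points.
The preimage of \(Z\) then has dimension less than the number of parameters, so its projection to the parameter space has empty interior.
\end{proof}

The \emph{error} of a pair \(a,b\in G\) is
\[
\ve(a,b)=a^{-1}b^{-1}f^{-1}ab .
\]
It is trivial exactly when \(f=aba^{-1}b^{-1}\).
We always write \(b'=fb\), so that \(ab=b'a\,\ve(a,b)\).
Direct computation gives
\begin{equation}\label{eq:error}
\ve(ax,b)=x^{-1}\,\ve(a,b)\,x^b,\qquad \ve(a,by)=(y^{-1})^a\,\ve(a,b)\,y .
\end{equation}
These identities let us move a factor of the error.

\begin{Lem}[Three moves]\label{lem:moves}
Let \(U\subset M\) be open and let \(e\in G(U)\).
\begin{enumerate}[(1)]
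\item \emph{The \(b\)-move.} If the error is \(\ve'e\), replacing \(a\) by \(a\,be^{-1}b^{-1}\) changes it to \((beb^{-1})\ve'\).
This move uses \(b\) only on \(U\), and alters \(a\) only on \(bU\).
\item \emph{The \(b^{-1}\)-move.} If the error is \(e\ve'\), replacing \(a\) by \(ae\) changes it to \(\ve'e^b\).
This move alters \(a\) only on \(U\).
\item \emph{The \(a^{-1}\)-move.} If the error is \(\ve'e\), replacing \(b\) by \(be^{-1}\) changes it to \(e^a\ve'\).
This move uses \(a\) only on \(a^{-1}U\), and alters \(b\) only on \(U\). \qed
\end{enumerate}
\end{Lem}

We turn to finger moves, where the hypothesis \(n\geq3\) is essential.
Let \(N\subset M\) be open, let \(A\subset N\) be compact, and let \(B\subset N\) be closed, each a finite union of submanifolds of codimension at least two.
Let \(A^\circ\subset A\) and \(B^\circ\subset B\) be relatively open submanifolds such that either
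\[
\text{(i)}\ \ \dim A^\circ+\dim B^\circ=n-1
\qquad\text{or}\qquad
\text{(ii)}\ \ \dim A^\circ=\dim B^\circ=n/2 .
\]
Call \(g\in G(N)\) \emph{regular} if \(gA\cap B\) consists of transverse intersections of \(gA^\circ\) with \(B^\circ\); in case (i) this means that \(gA\cap B=\varnothing\).
Write \(g\sim g'\) if \(g\) and \(g'\) are joined by a path of regular elements.

Take an arc from \(gA^\circ\) to \(B^\circ\) that otherwise misses \(gA\cup B\).
A \emph{finger move} on \(g\) is an isotopy, supported in a thin ball around the arc, that pushes \(gA\) along the arc and across \(B\).
In case (i) it is a crossing change, and in case (ii) it creates two intersection points.
Write \(g\to g'\) if \(g'\sim\beta g\), where \(\beta\) is a product of finger moves on \(g\) in disjoint balls.

\begin{Lem}\label{lem:finger}
\begin{enumerate}[(1)]
\item Suppose that \(g\to g'\).
Let \(E\) be a closed finite union of submanifolds of codimension at least two, containing no component of \(gA^\circ\) or of \(B^\circ\).
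Then \(g'\sim\beta g\) for some \(\beta\in G(N\ssm E)\).
\item Suppose that \(1\) and \(g\) are regular and are joined by an isotopy with \(g_tA\cap B\subset g_tA^\circ\cap B^\circ\) for all \(t\).
Then \(1\to g'\) and \(g\to g'\) for some regular \(g'\).
In case (i) we may take \(g'=1\).
\end{enumerate}
\end{Lem}

\begin{proof}
Conjugating \(\beta\) by an isotopy that preserves \(gA\) and \(B\) does not change the class of \(\beta g\).
By such isotopies we can shrink each ball toward its arc and move the arcs.
We can slide the endpoints off \(E\), because intersection points occur only in case (ii), where they do not disconnect the sheets.
The interiors of the arcs miss \(E\) by general position.
This proves (1).

For (2) we make three observations.
First, the relation \(\to\) depends only on \(\sim\)-classes.
Indeed, along a path \(g_t\) of regular elements, isotopy extension gives \(g_tA=h_tg_0A\) with \(h_t\) preserving \(B\), and \(h_t\) transports finger moves.

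Second, two systems of arcs for the same element can be made disjoint.
So if \(g_0\to g_1\) and \(g_0\to g_2\), then performing both systems gives \(g_3\) with \(g_1\to g_3\) and \(g_2\to g_3\).

Third, \(\to\) is transitive.
After a finger move, its ball can be shrunk, preserving both sheets, into any neighborhood of an arc in case (i), or of a Whitney disc in case (ii).
Further arcs generically miss these, as \(n\geq4\) in case (ii).
Hence further finger moves can be made off the ball.

Now make \(g_t\) generic.
It is regular except at finitely many times, at each of which it undergoes a finger move or the reverse of one.
The observations give \(g'\) by induction on the number of these times.
In case (i) the reverse of a finger move is again a finger move, so \(g\to1\).
\end{proof}

Choose a self-indexing Morse function \(\lambda\) on \(M\) with a single minimum \(s\), and let \(\Crit\) be its critical set.
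Choose a descending gradient-like flow \(\vp_t\) that is linear and diagonal in a chart at each critical point.
We take the unstable and stable eigenvalues to be
\[
(1,-n)\ \text{ at index}\leq k,\qquad (1,-1)\ \text{ at index } n/2,\qquad (n,-1)\ \text{ at index}\geq n-k .
\]
Let \(K\subset C\) be the unions of the unstable manifolds of dimension at most \(k\) and at most \(n-k-1\), respectively.
Define \(L\subset D\) in the same way from the stable manifolds.
These four sets are compact and have codimension at least two.
As \(t\to+\infty\), compact subsets of \(M\ssm D\) converge to \(K\), and those of \(M\ssm L\) converge to \(C\).
As \(t\to-\infty\), compact subsets of \(M\ssm C\) converge to \(L\), and those of \(M\ssm K\) converge to \(D\).

If \(n\) is odd, then \(C=K\) and \(D=L\).
If \(n\) is even, then \(C\) and \(D\) meet transversely at the critical points of index \(n/2\), which we call \emph{saddles}.
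Near a saddle the flow is \((u,v)\mapsto(e^{-t}u,e^tv)\).
The flow extends these coordinates to a neighborhood of any compact part of the two cells \(\{u=0\}\subset C\) and \(\{v=0\}\subset D\).
Since long orbit segments converge to broken trajectories, we have the following.
\begin{enumerate}
\item[(\(*\))] Given compact sets in \(M\ssm L\) and \(M\ssm K\), every sufficiently long orbit segment from the first to the second lies in one such chart, close to the two cells.
\end{enumerate}

As \(f\neq1\), we may place \(\Crit\) in a ball that \(f\) displaces.
After perturbing the Morse data near the finite set \(f^{\pm1}(\Crit)\), we have
\begin{equation}\label{eq:crit}
f^{\pm1}(\Crit)\cap(C\cup D)=\varnothing,\qquad f(s)\in W^s(s).
\end{equation}
Put \(\Sigma=\Crit\cup f(\Crit)\cup f^{-1}(\Crit)\).

\begin{Prop}\label{prop:position}
After replacing \(f\) by a conjugate that still satisfies \eqref{eq:crit}, there is \(\gamma\in G\), equal to the identity near \(K\cup L\cup\Sigma\), such that \(C'=\gamma C\) has the following properties.
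\begin{enumerate}[(1)]
\item There is an isotopy \(g_t\) from \(1\) to \(f\) such that, for all \(t\), we have \(g_tC'\cap L=g_tK\cap D=\varnothing\), and \(g_tC'\) is transverse to \(D\).
\item The finite sets \(Q=C'\cap D\) and \(Q'=fC'\cap D\) are disjoint.
\end{enumerate}
\end{Prop}

\begin{proof}
Before each application of Lemma~\ref{lem:finger}, we make \(f\) regular by conjugating it by a small generic diffeomorphism.
This is possible because \(f\) has no fixed point in \(C\cap D\), and it preserves the open conditions already obtained.
The sets \(A^\circ\) and \(B^\circ\) will be the unions of the cells of dimension \(k\) in \(K\) or \(L\), and of dimension \(n-k-1\) in \(C\) or \(D\).
In case (i) a generic isotopy satisfies the hypothesis of Lemma~\ref{lem:finger}(2).

Apply the lemma to \((A,B)=(C,L)\) and \(E=C\cup\Sigma\), which \eqref{eq:crit} permits.
We obtain \(\beta\in G(M\ssm E)\) with \(\beta f\sim1\).
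The isotopy of \(\beta\) fixes \(C\), so \(\beta f\beta^{-1}\sim1\).
Replace \(f\) by \(\beta f\beta^{-1}\), which does not change \(f^{\pm1}\) on \(\Crit\).
If \(n\) is odd, we are done with \(\gamma=1\).

Let \(n\) be even.
By isotopy extension, \(f=f_1f_2\) with \(f_1\in G(M\ssm L)\) and \(f_2\in G(M\ssm C)\).
Apply the lemma to \(f_1\) in \(N=M\ssm L\), with \((A,B)=(K,D\ssm L)\) and the same \(E\).
Replace \(f\) by the resulting conjugate \(\beta f\beta^{-1}=(\beta f_1)(f_2\beta^{-1})\).
Now \(f\) is joined to \(1\) by an isotopy that keeps \(C\) off \(L\) and \(K\) off \(D\).

We may therefore apply case (ii) to \((A,B)=(C,D)\) in \(M\), obtaining \(g'\).
Choose first \(\beta_1\in G(M\ssm E_1)\) and then \(\beta_0\in G(M\ssm E_0)\) with \(\beta_1f\sim g'\sim\beta_0\), where
\[
E_1=\Sigma\cup f(D\cup K\cup\Sigma),\qquad
E_0=K\cup L\cup\Sigma\cup(\beta_1f)^{-1}D\cup\beta_1fC .
\]
These choices are allowed: by \eqref{eq:crit} both sets are finite near each saddle, and \(E_1\) contains no top cell of \(fC\).
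Put \(\gamma=\beta_1^f\beta_0\).
The isotopy of \(\beta_1^f\) fixes \(D\), and that of \(\beta_0\) fixes \((\beta_1f)^{-1}D\).
Hence
\[
\gamma\sim\beta_0\sim\beta_1f\sim\beta_1f\beta_0=f\gamma .
\]
Multiplying this path on the right by \(\gamma^{-1}\) gives (1).
For the same reasons, \(Q=\beta_0C\cap D\) and \(Q'=\beta_1fC\cap D\).
A point of \(Q\) is a saddle or lies in the support of \(\beta_0\), and in neither case is it in \(\beta_1fC\).
This gives (2).
\end{proof}

\begin{Cor}\label{cor:factor}
We have \(f=\Phi\Psi\), where \(\Phi\) and \(\Psi\) are the ends of isotopies \(\Phi_t\) and \(\Psi_t\) starting at the identity, with the following properties.
Each \(\Phi_t\) preserves \(D\) and is the identity near \(L\), and each \(\Psi_t\) preserves \(C'\) and is the identity near \(K\).
Moreover, if \(b_0=\gamma\vp_T\) and \(T\to\infty\), then
\begin{enumerate}[(1)]
\item the vector field generating \(b_0\Phi_t^{-1}b_0^{-1}\) has support shrinking to \(C'\), and tends to zero uniformly on compact subsets of \(M\ssm K\);
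\item the vector field generating \(b_0^{-1}\Psi_tb_0\) has support shrinking to \(D\), and tends to zero uniformly on compact subsets of \(M\ssm L\).
\end{enumerate}
\end{Cor}

\begin{proof}
Let \(Y_t\) generate \(g_t\).
We want a vector field \(X_t\) that vanishes near \(L\) and equals \(Y_t\) near \(g_tK\).
If \(n\) is even, we also require
\[
X_t(v)=0\ \text{ near } D\ssm L,\qquad (X_t-Y_t)(u\circ\gamma^{-1}g_t^{-1})=0\ \text{ near } g_t(C'\ssm K).
\]
At a point of \(g_tC'\cap D\), the functions \(v\) and \(u\circ\gamma^{-1}g_t^{-1}\) form a coordinate system.
So these affine conditions can be solved locally, and hence globally by a partition of unity.

Let \(\Phi_t\) be the isotopy generated by \(X_t\), and let \(\Psi_t=\Phi_t^{-1}g_t\).
Then \(\Phi_t\) is the identity near \(L\) and preserves \(v\) near \(D\ssm L\).
Likewise, \(\Psi_t^\gamma\) is the identity near \(K\) and preserves \(u\) near \(C\ssm K\).
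The statements about supports follow.

Let \(X\) generate \(\Phi_t^{-1}\), and consider a point of a fixed compact subset of \(M\ssm K\) at which \((\vp_T)_*X\neq0\).
By (\(*\)), the orbit segment of length \(T\) ending there lies in a saddle chart and starts close to \(D\).
At the starting point \(X\) has only a \(u\)-component, which \(\vp_T\) multiplies by \(e^{-T}\).
This proves (1), and (2) is symmetric.
\end{proof}

The next definition lists the properties of a pair that will allow us to remove its error.

\begin{Def}\label{def:prepared}
A pair \((a,b)\) is \emph{prepared} if there are disjoint compact \(n\)-dimensional submanifolds with interiors \(U_+\) and \(U_-\), with \(U_+\) connected, such that the following hold.
\begin{enumerate}[(P1)]
\item We have \(b\ol U_+\subset U_+\) and \(b^{-1}\ol U_-\subset U_-\), and the sets \(\Lambda_\pm=\bigcap_{j\geq0}b^{\pm j}U_\pm\) are slim.
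The map \(b|_{U_+}\) is isotopic to the identity through embeddings of \(U_+\) in itself.
\item The error \(\ve(a,b)\) lies in \(G(U_+\cup U_-)\).
\item Let \(\Omega'\) be the set of points whose \(b'\)-orbit meets both \(aU_+\) and \(aU_-\).
Then \(\Omega'\) contains \(\Lambda=\Lambda_+\cup\Lambda_-\), and \(\dim(M\ssm\Omega')<n-1\).
\item Let \(\mathcal B=\bigcup_j b^{-j}U_+\).
Then \(a^{-1}|_{U_+}\) is isotopic to the inclusion through embeddings in \(\mathcal B\ssm U_-\).
\item There are open sets \(S\subset U_+\) and \(S'\subset M\ssm U_+\) such that
\[
b(S\cup S')\subset S,\qquad b'(S\cup S')\subset S',\qquad b'^jS\cap U_+=\varnothing\ \text{ for all } j\neq0,
\]
and the forward \(b\)-orbits in \(S\) converge to a fixed point \(s\in S\).
\end{enumerate}
\end{Def}

\section{Proofs}

We first construct a prepared pair and then remove its error.

\begin{Thm}\label{thm:exists}
For \(f\) as in Proposition~\ref{prop:position}, there is a prepared pair.
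\end{Thm}

\begin{proof}
If \(n\) is odd, the sets \(Q\), \(Q'\) and \(B\) below are empty, and everything said about them can be ignored.

Choose a union \(B\) of small open balls around the points of \(Q\).
Choose open neighborhoods \(V\supset C'\) and \(W\supset D\) with \(\ol V\cap\ol W\subset B\), and put \(W^+=W\cup B\).
For large \(\tau\), put
\[
U_+=\vp_\tau\{\lambda<k+\tfrac12\}\subset V,\qquad U_-=\vp_{-\tau}\{\lambda>n-k-\tfrac12\}\subset W .
\]
By Proposition~\ref{prop:position}, Corollary~\ref{cor:factor} and \eqref{eq:crit}, we can take these sets so small that \(\gamma\) is the identity on \(U_\pm\), that \(\ol W\cap f\ol V\) is as close to \(Q'\) as we wish, and that the following pairs of sets have disjoint closures:
\begin{itemize}
\item \(W^+\) and \(fU_+\cup f(\Crit)\cup\bigcup_t\Phi_t^{-1}U_+\);
\item \(fV\cup\Phi V\) and \(B\cup U_-\cup\Crit\);
\item \(U_-\) and \(V\cup B\);
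\item \(U_+\) and \(\{f(s)\}\).
\end{itemize}
Choose a small ball \(S\subset U_+\ssm f\ol V\) around \(s\) such that \(S'=fS\) has closure in \(W^s(s)\ssm(\ol{W^+}\cup\ol U_+)\).
All of these sets stay fixed, and \(b_0=\gamma\vp_T\) with \(T\) large.

\smallskip
\emph{Step 1: Localizing the error.}
Put \(\hat\Phi=b_0\Phi b_0^{-1}\) and \(\hat\Psi=\Psi^{b_0\Phi}\).
Then
\[
\ve(\Phi\hat\Phi,b_0)=\hat\Phi^{-1}\hat\Psi^{-1}.
\]
By Corollary~\ref{cor:factor}, \(\hat\Phi^{-1}\) and \(\hat\Psi\) are generated by vector fields that are supported in \(V\) and \(W\), respectively, and are very small on \(B\).
Multiply these fields by a fixed bump function that is supported in \(B\) and equals one near \(\ol V\cap\ol W\).
This yields \(\hat\Phi^{-1}=\sigma_1e_+\) and \(\hat\Psi^{-1}=e_-\sigma_2\), where
\[
\sigma_1\in G(B\cap V),\quad \sigma_2\in G(B\cap W),\quad e_+\in G(V\ssm\ol W),\quad e_-\in G(W\ssm\ol V).
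\]
Factors with disjoint supports commute, so the error is \(e_-\sigma e_+\) with \(\sigma=\sigma_1\sigma_2\).

A \(b\)-move takes \(e_+\) into \(G(U_+)\), and a \(b^{-1}\)-move takes \(e_-\) into \(G(U_-)\).
The first member of the pair is now \(a_1=\Phi\hat\Phi(b_0e_+^{-1}b_0^{-1})e_-\).
Since \(\Phi^{-1}B\) misses \(V\), so does \(a_1^{-1}B\).
An \(a^{-1}\)-move followed by a \(b^{-1}\)-move therefore takes \(\sigma\) into \(G(U_-)\).
We arrive at the pair
\[
a=\sigma a_1,\qquad b=b_0\sigma^{-1},
\]
which satisfies (P2).

As \(T\to\infty\), every factor of \(a\) other than \(\Phi\) tends to the identity, together with its isotopy, uniformly on compact subsets of \(M\ssm(K\cup L)\).
Such isotopies keep points near \(K\) near \(K\), and likewise for \(L\).
It follows that \(a^{-1}|_{U_+}\) is isotopic to \(\Phi^{-1}|_{U_+}\), and hence to the inclusion, within \(M\ssm\ol{W^+}\).
This set lies in \(\mathcal B\ssm U_-\), so (P4) holds.
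It also follows that \(aU_+\) and \(aU_-\) contain neighborhoods of \(fK\) and \(L\) that do not depend on \(T\).
Hence
\begin{equation}\label{eq:trap}
b'(M\ssm W^+)\subset aU_+\cap fU_+,\qquad b'^{-1}(M\ssm fV)\subset aU_-\cap U_- .
\end{equation}
In particular, \(M\ssm W^+\) is forward invariant under \(b'\), and \(M\ssm fV\) is backward invariant.
As \(b(S\cup S')\subset S\) for large \(T\), we obtain (P5).

\smallskip
\emph{Step 2: A dimension estimate.}
Let \(Z_1\) be the set of points whose backward \(b'\)-orbit stays in \(f\ol V\).
Let \(Z_2\) be the set of points whose forward \(b'\)-orbit stays in \(\ol{W^+}\).
The set \(Z=Z_1\cup Z_2\) is closed, and \(M\ssm Z\subset\Omega'\) by \eqref{eq:trap}.
We claim that \(\dim Z<n-k\) for large \(T\).
We treat \(Z_1\); for \(Z_2\), reverse time.

Consider first the compact invariant set \(X=\bigcap_{j\geq0}b'^j(M\ssm W^+)\), near which \(b'=f\gamma\vp_T\).
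Use a metric that is Euclidean in the linear charts.
A forward orbit of \(\vp_t\) starting in \(M\ssm W^+\) spends a uniformly bounded time outside the charts at critical points of index at most \(k\).
In these charts, \((k+1)\)-dimensional volumes have logarithmic derivative at most \(k-n<0\).
Thus \(\|\bigwedge^{k+1}Db'\|<1\) on \(X\) for large \(T\), and Theorem~\ref{thm:DO} gives \(\dim X<k+1\leq n-k\).

A point of \(Z_1\ssm X\) is an iterate of a point whose backward orbit stays in \(W\cap f\ol V\), and hence near \(Q'\).
Let \(X'\) be the set of the latter points.
It is empty unless \(n=2m\) is even, in which case we must show that \(\dim X'<m+1\).

Put \(g=f\gamma\).
For a backward orbit \(x_0,x_{-1},\dots\) in \(X'\), let \((u_j,v_j)\) be the saddle coordinates of \(g^{-1}x_j\).
Writing \(g=(g^u,g^v)\) in these coordinates, (\(*\)) gives
\[
(u_{j+1},v_{j+1})=\bigl(e^{-T}g^u(u_j,v_j),\ e^Tg^v(u_j,v_j)\bigr).
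\]
As \(gC\) is transverse to \(D\), the functions \((u,g^v)\) are coordinates near each point of \(g^{-1}Q'\).
Take two such orbits that are near the same points of \(Q'\) at times \(0,-1,\dots,-i\).
Let \(\alpha_j\) and \(\delta_j\) be the distances between their \(u_j\)-coordinates and between their \(v_j\)-coordinates.
For a constant \(\kappa\geq1\) independent of \(T\), and for \(-i\leq j<0\),
\[
\alpha_{j+1}\leq\kappa e^{-T}(\alpha_j+e^{-T}\delta_{j+1}),\qquad
\delta_j\leq\kappa(\alpha_j+e^{-T}\delta_{j+1}).
\]
Put \(\rho=2\kappa e^{-T}\).
For large \(T\), the inequality \(\delta_{j+1}\leq2\kappa\alpha_{j+1}\) implies both \(\alpha_{j+1}\leq\rho\alpha_j\) and \(\delta_j\leq2\kappa\alpha_j\).
By induction, either \(\alpha_0\leq\delta_0\) or \(\alpha_0=O(\rho^i)\).
So \(X'\) is covered by \(O(|Q'|^i\rho^{-mi})\) sets of diameter \(O(\rho^i)\).
Its dimension is at most \(m+\log|Q'|/\log(1/\rho)\), which is less than \(m+1\) for large \(T\).
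This proves the claim, and we now fix \(T\).

\smallskip
\emph{Step 3: Moving the attractor and the repeller off \(Z\).}
Let \(p\) be a critical point in \(K\cup L\).
Then \(p\notin f\ol V\) and \(b'(p)=f(p)\notin\ol{W^+}\), so \(p\notin Z\).
For each such \(p\neq s\), choose a closed ball around \(p\) that lies in \(U_+\) or in \(U_-\cap aU_-\), misses \(f\ol V\cup S\cup S'\), and has \(b'\)-image disjoint from \(\ol{W^+}\).
Choose a concentric ball that \(b\) and \(b^{-1}\) map into the interior of the first.
Let \(\theta\) be a diffeomorphism close to the identity and supported in the shells between these balls.
Replacing \(b\) by \(b\theta\) does not change \(Z\), which is disjoint from the balls, and it preserves \eqref{eq:trap}, (P4) and (P5).

On \(U_+\) we have \(b\theta=\vp_T\theta\).
This map is isotopic to the identity within \(U_+\), and it decreases \(\lambda\) except at the critical points.
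So the new attractor \(\Lambda_+\) is the union of the forward images of the local unstable discs of the critical points in \(U_+\).
The repeller \(\Lambda_-\) has the symmetric description, and (P1) follows.

An orbit that starts in one of these discs and reaches \(Z\) must first visit the interior of a shell, and it is not periodic.
Varying \(\theta\) near that visit moves the later points of the orbit in all directions.
Since \(k+\dim Z<n\), Lemma~\ref{lem:gp} provides \(\theta\) for which \(\Lambda\cap Z=\varnothing\).
This is (P3).

Finally, \(\ve(a,b\theta)=(\theta^{-1})^a\ve(a,b)\theta\) is a product of an element of \(G(U_-)\) and an element of \(G(M\ssm\ol{W^+})\).
A \(b\)-move on the second factor restores (P2).
It multiplies \(a\) on the right by an element of \(G(U_+)\), which affects neither (P3) nor (P4).
\end{proof}

\begin{Thm}\label{thm:absorb}
If there is a prepared pair, then \(f\) is a commutator in \(G\).
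\end{Thm}

\begin{proof}
Let \((a,b)\) be prepared.
The map \(b\) stays fixed until Step~5.

\smallskip
\emph{Step 1: A flexible conjugacy.}
Let \(\Omega\) be the set of points whose \(b\)-orbit meets both \(U_+\) and \(U_-\).
It is open and disjoint from \(\Lambda\), and its compact subsets converge to \(\Lambda_\pm\) under \(b^{\pm j}\).
So \(b\) acts freely and properly on \(\Omega\).
Call a diffeomorphism \(c\colon\Omega\to\Omega'\) with \(cb=b'c\) \emph{realizable} if, for every compact \(X\subset\Omega\) and every open \(N'\supset\Lambda\), there is \(\tilde a\in G\) with
\[
\tilde a=c\ \text{ on } X,\qquad \ve(\tilde a,b)\in G(N').
\]

Apply \(j\) successive \(b\)-moves to the part of the error in \(U_+\), and \(j\) successive \(b^{-1}\)-moves to the part in \(U_-\).
We obtain \(a_j\in a\,G(bU_+\cup U_-)\) with error in \(G(b^jU_+\cup b^{-j}U_-)\).
The \(a_j\) stabilize on compact subsets of \(M\ssm\Lambda\).
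Their limit is an open embedding \(c_0\colon M\ssm\Lambda\to M\) with \(c_0b=b'c_0\).

We check that \(c_0\Omega=\Omega'\).
The map \(a^{-1}b'a=b\,\ve(a,b)^{-1}\) agrees with \(b\) outside \(U_+\cup U_-\) and sends \(U_\pm\) onto \(bU_\pm\).
For either of these two maps, an orbit that meets both \(U_-\) and \(U_+\) passes through \(bU_-\ssm U_-\), and the same points of this set reach \(U_+\).
As \(c_0=a\) there, \(c_0\Omega=\Omega'\).

So \(c_0\) is realizable.
By (P3), the sets \(\Omega\) and \(\Omega'\) are connected and have full measure.
Their quotients
\[
O=\Omega/\langle b\rangle,\qquad O'=\Omega'/\langle b'\rangle
\]
are connected \(n\)-manifolds.
Fix a neighborhood \(U_0\) of \(\Lambda_+\) with closure in \(U_+\cap\Omega'\).
By (P4), \(c_0^{-1}|_{U_0}\) is isotopic to the inclusion within \(\mathcal B\).

To \emph{modify} \(c\) will mean to compose it with the lift of a compactly supported isotopy of \(O\) or, equivalently, of \(O'\).
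Modifications preserve realizability.
Indeed, by fragmentation it suffices to treat a lift \(\prod_{i\in\mathbb Z}b^ixb^{-i}\), where \(x\in G(E)\) and \(E\) is a ball whose closure injects in \(O\).
Let \(x_J\) be the product over \(|i|\leq J\), with \(J\) large.
Let \(\tilde a\) realize \(c\) on \(x_JX\), with error \(\ve\) supported so close to \(\Lambda\) that it commutes with \(x_J\).
Then \eqref{eq:error} gives
\[
\ve(\tilde ax_J,b)=\ve\cdot(b^Jx^{-1}b^{-J})(b^{-J-1}xb^{J+1})\in G(N').
\]
Below, \(c\) always denotes the result of finitely many modifications of \(c_0\).
As \(\Omega\subset\mathcal B\), the map \(c^{-1}|_{U_0}\) remains isotopic to the inclusion within \(\mathcal B\).

\smallskip
\emph{Step 2: Separating a copy of \(\Lambda\) from its translates.}
The set \(\Lambda\) need not inject in \(O'\), because it is \(b\)-invariant and \(f\) may have many fixed points.
We remove the overlaps one disc at a time.

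Since \(U_+\) is the interior of a compact manifold, there is \(p\) such that each compact subset of \(U_+\) is covered by the interiors of \(p\) closed balls embedded in \(U_+\).
We will find \(c\), an integer \(r\), and positive integers \(n_1,\dots,n_t\), where \(t=r+p+1\), such that the maps
\[
\iota_0=\mathrm{id},\qquad \iota_l=b^{n_l}c^{-1}\iota_{l-1}\quad(1\leq l\leq t)
\]
are defined near \(\Lambda\), and the sets \(\Lambda_l=\iota_l(\Lambda)\) satisfy:
\begin{enumerate}[(a)]
\item \(\Lambda_l\subset U_0\) for \(l\geq1\);
\item the \(b\)-orbit of \(\Lambda_l\) misses the \(b'\)-orbits of \(\Lambda_0,\dots,\Lambda_{l-1}\);
\item \(\Lambda_l\) injects in \(O'\) for \(l\geq r\), and \(\iota_l(s)\in S\) for \(l>r\).
\end{enumerate}

Write \(\Lambda\) as a union of closed discs \(\Delta_1,\Delta_2,\dots\) of dimension at most \(k\), each injecting in \(O'\).
Let \(R_l\) be the set of pairs of distinct points of \(\Lambda\) whose images under \(\iota_l\) lie on the same \(b'\)-orbit.
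It is compact, because \(b'\) acts freely and properly on \(\Omega'\).
We arrange inductively that (a) and (b) hold, that \(\iota_l(\Delta_l)\subset S\), and that \(R_l\subset R_{l-1}\).

At stage \(l\) we use only modifications supported off the images of \(\Lambda_1,\dots,\Lambda_{l-1}\) in \(O\).
These leave \(\iota_1,\dots,\iota_{l-1}\) unchanged near \(\Lambda\).
The complement of those images is connected, and by (b) it contains the image of \(c^{-1}\Lambda_{l-1}\).
Since \(R_{l-1}\subset R_0\), the disc \(c^{-1}\iota_{l-1}(\Delta_l)\) embeds in this complement.
We shrink it and move it into the image of \(S\cap\Omega\).
For large \(n_l\), we then have \(\iota_l(\Delta_l)\subset S\) and \(\Lambda_l\subset U_0\).

Now make a small generic modification near the image of \(\Lambda_l\).
As \(2k<n\), Lemma~\ref{lem:gp} gives (b).
Points of \(\Lambda_l\) on different \(b\)-orbits can be moved independently.
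So the same lemma, applied to such pairs and the graphs of the maps \(b'^j\), puts them on different \(b'\)-orbits.
Two distinct points have \(\iota_l\)-images on the same \(b\)-orbit exactly when they form a pair in \(R_{l-1}\).
Hence \(R_l\subset R_{l-1}\), which completes stage \(l\).

By (P5), no pair in \(R_l\) contains a point of \(\Delta_l\).
The decreasing compact sets \(R_l\) thus have empty intersection, and \(R_r=\varnothing\) for some \(r\).
We stop there and perform \(p+1\) more stages with \(\Delta_l=\{s\}\).
This gives (c).

\smallskip
\emph{Step 3: Balls in which to cancel commutators.}
By (P5), distinct points of \(S\) lie on distinct \(b'\)-orbits, and distinct points of \(S'\) lie on distinct \(b\)-orbits.

For \(r<l<t\), put \(\zeta_l=b^{j_l}\iota_l(s)\in S\), with \(j_l\) large.
These points are distinct, and they miss the \(b'\)-orbit of \(\Lambda_0\) by (b).
They are close to \(s\), so they also miss the \(b'\)-orbits of \(\Lambda_1,\dots,\Lambda_{t-1}\), which are closed in \(\Omega'\) and by (b) do not contain \(s\).
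For other \(l\), put \(j_l=0\).

Choose generic points \(y\in S\) and \(y^*\in S'\), and put \(y_i=b^iy\) and \(y_i^*=b'^iy^*\) for \(0\leq i\leq6\).
These points lie in \(\Omega\cap\Omega'\), off all \(b\)-orbits and \(b'\)-orbits of the \(\Lambda_l\) and the \(\zeta_l\).
Moreover, \(y,y_0^*,\dots,y_6^*\) are distinct in \(O\), and \(y^*,y_0,\dots,y_6\) are distinct in \(O'\).

We can prescribe the germs of \(c\) at such points by modifications that leave every \(\iota_l\) unchanged near \(\Lambda\), provided the prescribed germs are isotopic to the inclusion in \(M\).
Indeed, the union of \(M\ssm\Omega'\) with the \(b'\)-orbits of \(\Lambda_0,\dots,\Lambda_{t-1}\) is closed and has dimension less than \(n-1\).
Generic isotopies of the germs avoid this union and do not collide in \(O'\), so isotopy extension applies.

We prescribe \(c(y)=y^*\), so that \(c(y_i)=y_i^*\).
We then prescribe the germs of \(c\) at \(y_0^*,y_1^*,y_4^*,y_5^*,y_6^*\) so that, for a small open ball \(E_0\) around \(y\) and for \(E_i=b^iE_0\),
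\begin{equation}\label{eq:gadget}
c^2=b^2\ \text{ on } E_0\cup E_4,\qquad c^2=\mathrm{id}\ \text{ on } E_1\cup E_5,\qquad c^2=b^{-3}\ \text{ on } E_6 .
\end{equation}
Put \(E_i^*=cE_i\).
We take \(E_0\) so small that these fourteen balls have disjoint closures, which miss the \(b\)-orbits of the \(\Lambda_l\) and of the \(c^{-1}(\zeta_l)\), and that the closures of \(E_0,E_0^*,\dots,E_6^*\) embed disjointly in \(O\).
One more modification, supported off the \(\Lambda_l\) and off the images of all these balls except \(E_2^*\), achieves
\begin{equation}\label{eq:exit}
c^{-1}(\zeta_l)\in E_2^*\qquad(r<l<t).
\end{equation}

\smallskip
\emph{Step 4: An equicontinuous return map.}
Let \(N_\pm=b^{\pm j}U_\pm\) and \(N=N_+\cup N_-\).
Take \(j\) so large that every \(\iota_l\) is defined on \(\ol N\), and that:
\begin{itemize}
\item \(\iota_l(\ol N_+)\subset U_0\) for \(0\leq l<t\);
\item the sets \(\iota_l(\ol N)\) with \(0\leq l<t\) have disjoint images in \(O'\), and those with \(l\geq r\) inject in \(O'\);
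\item the \(b\)-orbits of the sets \(\iota_l(\ol N)\) with \(1\leq l\leq t\) miss the fourteen balls.
\end{itemize}
Put \(h=\iota_t\).
On compact subsets of \(\mathcal B\), the map \(b\) is isotopic to the inclusion within \(\mathcal B\), by (P1).
By Step~1, the same is therefore true of \(h|_{\ol N_+}\).
A high power of \(b\) carries this isotopy into \(N_+\), and \(b|_{N_+}\) is isotopic to the identity within \(N_+\).
So, after increasing \(n_t\), we have \(h(\ol N)\subset N_+\ssm\Lambda\), and \(h|_{N_+}\) is isotopic to the identity within \(N_+\).

The purpose of Step~2 was to obtain the following freedom.
Given any \(\nu_l\in G(N)\) for \(r<l\leq t\), a modification of \(c\) replaces each \(\iota_l\) by \(\iota_l\nu_l\).
Namely, put \(\nu_r=1\), and precompose \(c^{-1}\) with the equivariant extensions of the maps \(\iota_{l-1}\nu_l\nu_{l-1}^{-1}\iota_{l-1}^{-1}\).
This is possible because the sets \(\iota_{l-1}(N)\) embed disjointly in \(O'\).
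It changes neither \(\iota_0,\dots,\iota_r\) nor the restriction of \(c\) to the fourteen balls.
We use this freedom three times.

First, perturb \(h\).
By Lemma~\ref{lem:gp}, we may assume for every \(l<r\) that \(\iota_l(h\Lambda)\) injects in \(O'\), with image disjoint from that of \(\Lambda_l\).
For \(r\leq l<t\) this is automatic.
Choose a compact neighborhood \(Y\subset N_+\ssm\Lambda\) of \(h\Lambda\) such that
\begin{equation}\label{eq:Y}
\iota_l(Y)\text{ injects in } O',\text{ with image disjoint from that of }\Lambda_l\qquad(0\leq l<t).
\end{equation}

Second, we arrange that
\begin{equation}\label{eq:equi}
h(Y\cup\Lambda)\subset\Int Y,\quad\text{and the iterates of } h \text{ are equicontinuous on } Y .
\end{equation}
Let \(A\) be the complement in \(\ol N_+\) of an open boundary collar.
By isotopy extension, there is \(\nu\in G(N_+)\) agreeing on \(A\) with a high power of \(b\), so that \(h\nu(A)\subset\Int Y\).
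There is also \(\omega\in G(N_+)\) agreeing with \(h\nu\) on \(A\).
Let \(\mu\in G(N_+)\) slide points inward along the lines of a slightly longer collar, far enough that \(\mu\omega^{-1}(Y\cup\Lambda_+)\subset A\).
We take \(\mu\) to act on all these lines by the same map of the interval, moving one open subinterval.
Then \(\mu A\subset A\), and the iterates of \(\mu\) converge uniformly on \(A\).
Replace \(h\) by \(h\nu\mu\omega^{-1}\), which does not change it on \(N_-\).
On \(Y\cup\Lambda_+\) the new map equals \(\omega\mu\omega^{-1}\) and takes values in \(\omega A\subset\Int Y\).
This proves \eqref{eq:equi}.

Third, cover \(Y\) by the interiors of \(p\) closed balls \(P_l\subset N_+\), indexed by \(r<l<t\).
As \(N_+\) is connected, there are \(\nu_l\in G(N_+)\) carrying \(P_l\) into an arbitrarily small neighborhood of \(s\).
By \eqref{eq:exit}, after replacing \(\iota_l\) by \(\iota_l\nu_l\) and keeping \(h\) unchanged, we have
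\begin{equation}\label{eq:P}
c^{-1}b^{j_l}\iota_l(P_l)\subset E_2^*\qquad(r<l<t).
\end{equation}
Property \eqref{eq:Y} persists, and \(c\) is now fixed.

\smallskip
\emph{Step 5: Moving the error into a ball.}
Let \(X\subset\Omega\) be a compact set containing the fourteen balls and all the sets \(b^jc^{-1}\iota_{l-1}(\ol N)\) with \(1\leq l\leq t\) and \(0\leq j\leq n_l+j_l\).
Choose an open neighborhood \(N_0\subset N\ssm X\) of \(\Lambda\) such that \(hN_0\subset Y\), and such that \(\iota_l(N_0)\) and \(\iota_l(Y)\) have disjoint images in \(O'\) for \(0\leq l<t\).
The sets \(N_i=h^iN_0\) are pairwise disjoint, and they lie in \(Y\) for \(i\geq1\).
Since \(c\) identifies \(O\) with \(O'\), the choice of \(N\) and \eqref{eq:Y} show that
\begin{equation}\label{eq:disjoint}
\text{the sets }\iota_l(N_i),\ \ i\geq0,\ 1\leq l\leq t,\ \text{ have pairwise disjoint \(b\)-orbits.}
\end{equation}

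As \(c\) is realizable, we may replace \(a\) by an element that equals \(c\) on \(X\) and has error in \(G(N_0)\).
By \eqref{eq:equi}, the set \(N_0\) is covered by open sets \(U\) such that each \(h^iU\) with \(i\geq1\) lies in one of the balls \(P_l\).
Fragment the error as \(e_q\cdots e_1\) with respect to this cover.

We now send the error around circuits \(i=0,1,\dots,q\).
Circuit \(i\) has \(t\) legs.
Leg \(l\) consists of one \(a^{-1}\)-move followed by \(n_l\) successive \(b\)-moves, and it carries the traveling part of the error from \(\iota_{l-1}(N_i)\) to \(\iota_l(N_i)\).
A full circuit thus conjugates this part by \(h\) and carries it from \(N_i\) to \(N_{i+1}\).

At the start of circuit \(i\geq1\), the rightmost traveling factor is \(h^ie_ih^{-i}\), which is supported in some \(P_l\).
Immediately after leg \(l\), we detach this factor and apply to it \(j_l\) successive \(b\)-moves and then one \(a^{-1}\)-move.
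By \eqref{eq:P} it lands in \(G(E_2^*)\), where we leave it.
From the first move of this detour onward, it commutes with the remaining traveling factors, because \(\iota_l(N)\) injects in \(O\).

Each move alters \(a\) or \(b\), so we must check that it uses only their original values.
Leg \(l\) of circuit \(i\) uses \(a\) and then \(b\), both at points of \(X\) on the \(b\)-orbit of \(\iota_l(N_i)\).
It alters \(a\) only on that orbit, after having used it.
It alters \(b\) only on its starting set, which is either \(N_0\), and so disjoint from \(X\), or lies on the orbit of the preceding leg.
A detour uses \(b\) on the orbit of the leg just completed, before \(b\) is altered there.
It uses \(a\) only on \(E_2^*\), and it alters \(a\) and \(b\) only on the orbit of that leg.
By \eqref{eq:disjoint}, no move uses an altered value.

After circuit \(q\), the whole error lies in \(G(E_2^*)\).
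On the fourteen balls, \(b\) is unchanged and \(a\) still equals \(c\).

\smallskip
\emph{Step 6: Cancelling the error.}
An \(a^{-1}\)-move takes the error into \(G(E_2)\).
By Theorem~\ref{thm:ball}, it is a product \(\kappa_1\kappa_2\) of two commutators in \(G(E_2)\).
Using \eqref{eq:gadget}, carry \(\kappa_2\) along
\[
E_2\xrightarrow{\ b\ }E_3\xrightarrow{a^{-1}}E_6^*\xrightarrow{a^{-1}}E_6 .
\]
So far this step has altered \(a\) only on \(E_3\), and \(b\) only on \(E_2^*\cup E_3\cup E_6^*\).
None of these values is used again.

Write \(\kappa_1=\xi\eta^{-1}\xi^{-1}\eta\) with \(\xi,\eta\in G(E_2)\), and put \(w=\xi^b\in G(E_1)\).
The map \(a\) interchanges \(E_1\) and \(E_1^*\) and is an involution on their union, so \(ww^a\) commutes with \(a\).
It also commutes with the error.
By \eqref{eq:error}, replacing \(b\) by \(bww^a\) does not change the error.
Having done this, carry the factor \(\eta\) around the loop
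\[
E_2\xrightarrow{a^{-1}}E_0^*\xrightarrow{a^{-1}}E_0\xrightarrow{\ b\ }E_1\xrightarrow{\ b\ }E_2 .
\]
By \eqref{eq:gadget}, the composite of these four maps was the identity before the replacement, so it is now \(\xi\).
The factor returns on the left as \(\xi\eta\xi^{-1}\) and cancels \(\xi\eta^{-1}\xi^{-1}\).
The same argument, with \(E_4,E_5,E_6\) in place of \(E_0,E_1,E_2\), cancels the commutator in \(G(E_6)\).
The error is now trivial, and so \(f=aba^{-1}b^{-1}\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The identity is a commutator.
If \(f\neq1\), then a conjugate of \(f\) is a commutator by Proposition~\ref{prop:position} and Theorems~\ref{thm:exists} and~\ref{thm:absorb}, and hence so is \(f\).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Write \([x,y]=xyx^{-1}y^{-1}\).
The group \(\pi_1(F)\) has a presentation with the single relation \([x_1,y_1]\cdots[x_g,y_g]=z_1\cdots z_r\), where the \(z_i\) are the boundary loops.
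By Theorem~\ref{thm:main}, \(f_1\cdots f_r=[a,b]\) for some \(a,b\in G\).
Send \(z_i\) to \(f_i\), send \(x_1\) and \(y_1\) to \(a\) and \(b\), and send the other generators to the identity.
This proves (1).
Part (2) follows from the identity \([a,b]=(ab)^2(b^{-1}a^{-1}b)^2(b^{-1})^2\).
\end{proof}

\end{document}
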